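\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\Gamma}
\newcommand{\Bl}{\mathcal{B}\ell}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\dom}{dom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Torsion and divisibility in the knot concordance group]{Torsion, Divisibility and Higher-Order Signatures in the Knot Concordance Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

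\begin{document}

\begin{abstract}
It is not known whether the (smooth or topological) knot concordance group $\C$ contains odd torsion or infinitely divisible elements. We define a subgroup $\N\subset\C$, by a splitting condition on slice disks for $-K\#K$, and prove that
$$
\C/\N\cong \Z^\infty\oplus\Z_2^\infty\oplus\Z_4^{c},\qquad 0\leq c\leq\infty .
$$
Every knot in $\N$ is algebraically slice, has vanishing Casson-Gordon invariants, and has vanishing Cochran-Orr-Teichner obstructions of all orders. Hence the same is true of every knot of odd order and of every knot divisible by all powers of two. Moreover, any knot that one of these invariants shows to be non-slice is detected by a homomorphism from $\C$ to $\Z$ or $\Z_4$. There is a parallel statement at each level of the $(n)$-solvable filtration, so that higher-order signatures, which detect $2$-torsion in every $\F_n/\F_{n.5}$, detect odd torsion in none of them.
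\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Two oriented knots in $S^3$ are concordant if they cobound an annulus in $S^3\times[0,1]$, and a knot is slice if it bounds a disk in $B^4$. Connected sum makes the concordance classes into a countable abelian group $\C$. The slice knots represent zero, and the inverse of $K$ is its reversed mirror image $-K$. The isomorphism type of $\C$ is unknown. In particular, it is not known whether $\C$ has elements of finite order greater than two, or non-zero elements that are infinitely divisible (see the survey \cite{Li2}). Much of what is known is organized by the $(n)$-solvable filtration
$$
\cdots\subset\F_{n.5}\subset\F_n\subset\cdots\subset\F_1\subset\F_{0.5}\subset\F_0\subset\C
$$
of Cochran, Orr and Teichner \cite{COT}, and by its quotients $\mathbb{G}_n=\F_n/\F_{n.5}$. This paper determines, up to the number of summands of order four, the structure of a quotient of $\C$ that retains everything detected by the obstructions of \cite{CG} and \cite{COT}.

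We first recall some history. Following Fox and Milnor \cite{FM}, Levine \cite{Le} computed the quotient of $\C$ by the \textbf{algebraically slice} knots:
\begin{equation}\label{eq:levine}
\C/\F_{0.5}\cong\Z^\infty\oplus\Z_2^\infty\oplus\Z_4^\infty .
\end{equation}
Casson and Gordon \cite{CG} showed that $\F_{0.5}\neq0$, and their invariants were used by Jiang \cite{Ji} and Livingston \cite{Li1} to find copies of $\Z^\infty$ and $\Z_2^\infty$ in it. Von Neumann signature defects opened the way to the deeper terms \cite{COT}\cite{COT2}\cite{CT}. With them Cochran, Harvey and Leidy \cite{CHL1}\cite{CHL2}\cite{CHL3} proved that, for every $n\geq 2$,
\begin{equation}\label{eq:chl}
\Z^\infty\oplus\Z_2^\infty\subset\mathbb{G}_n .
\end{equation}
Further such subgroups were found by Cha \cite{Cha} and Jang \cite{Ja}, using signatures over amenable groups.

The statements \eqref{eq:levine} and \eqref{eq:chl} are of different kinds. The first concerns all knots and says that certain phenomena do not occur, while the second exhibits examples. The difficulty in extending \eqref{eq:levine} is that the later invariants are not homomorphisms. To show that $3K$ is not slice one must examine every self-annihilating submodule of the sum of three copies of the Alexander module of $K$, and most of these bear no evident relation to submodules of a single copy. As is pointed out in \cite{CHL3}, this lack of additivity is what allows signatures to detect elements of order two. It leaves open the possibility that they also detect elements of order three, or divisible elements. Finite order has been excluded for particular classes of knots, as in \cite{LN}, and groups that capture the metabelian invariants have been proposed in \cite{Gi}\cite{Po}. But we know of no earlier general restriction on torsion or divisibility below the level of \eqref{eq:levine}.

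We give such a restriction at all levels at once. The knot $-K\#K$ is always slice. Roughly, we call $K$ \textbf{negligible} if $-K\#K$ has a slice disk for which the kernel on Alexander modules is a direct sum of submodules of the two summands (Definition~\ref{def:negligible}). We show that the negligible knots form a subgroup $\N$, and that
\begin{equation}\label{eq:main}
\C/\N\cong\Z^\infty\oplus\Z_2^\infty\oplus\Z_4^{c}\quad\text{for some }0\leq c\leq\infty .
\end{equation}
We also show that a negligible knot cannot be told from a slice knot by the invariants of Levine, of Casson-Gordon, or of Cochran-Orr-Teichner of any order. The precise statement is Theorem~\ref{thm:main}. It has the following consequences for an arbitrary knot $K$.
\begin{itemize}
\item If $K$ has odd order in $\C$, or is divisible by every power of two, then all of these invariants vanish for $K$.
\item If one of them obstructs $K$ from being slice, then some homomorphism from $\C$ to $\Z$ or $\Z_4$ is non-zero on $K$.
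\item If one of them obstructs $4K$ from being slice, then some homomorphism $\C\to\Z$ is non-zero on $K$. So $K$ has infinite order and is divisible by only finitely many integers.
\end{itemize}
Replacing slice disks by $(h)$-solutions gives subgroups $\N_h\supset\F_h$ with parallel properties. We obtain an epimorphism
$$
\mathbb{G}_n\twoheadrightarrow\frac{\F_n}{\F_n\cap\N_{n.5}}
$$
onto a direct sum of cyclic groups of orders $2$, $4$ and $\infty$, and the obstructions of order $n$ vanish on its kernel. The construction of \cite{CHL3} gives elements of order two that survive in this quotient (Theorem~\ref{thm:examples}).

The proof treats a slice disk for a connected sum as a linear relation between the Alexander modules of the summands, much as is done for tangles in \cite{CiT}. Such disks can be joined into networks, and a meridional twist can be inserted at any joint. Because $1-t$ is invertible, the twisted and untwisted joints have complementary kernels. This is the homological side of Zeeman's theorem that $1$-twist-spun knots are trivial \cite{Ze}. It turns out to supply enough slice disks to cut any Alexander module into simple pieces. A simple piece either cancels only against a single mirror image of itself, or is governed by Hermitian forms over a division ring. The second case follows a familiar pattern in Witt theory \cite{QSS}. The first resembles the unique factorization found recently by Sato and Yasuhara \cite{SY} for the complement of $\C$ in certain concordance groups of links. Our vanishing theorem develops an idea from the polynomial splitting theorems of S.-G.~Kim \cite{Ki} and of M.~H.~Kim, S.-G.~Kim and T.~Kim \cite{KKK}, namely to use coefficient systems that are abelian on one summand.

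We do not prove that $\C$ itself has no odd torsion. Rather, \eqref{eq:main} confines that question, and the question of divisibility, to $\N$. In the smooth category $\N$ is non-zero, since it contains the knots of Alexander polynomial one. We do not know whether it is zero in the topological category, or whether $\N_h=\F_h$, and we do not determine $c$. Throughout, $\C$ may be taken to be either the smooth or the topological concordance group.

\section{The negligible knots}\label{sec:negligible}

\subsection{Forms and Relations}

Let $\Lambda$ be one of the rings
$$
\Q[t^{\pm1}],\qquad \Z_p[t^{\pm1}]\ \ (p\text{ prime}),\qquad \Z[t]/(t^q-1)\ \ (q\text{ a prime power}).
$$
If $Y$ is a connected space and $\mu\subset Y$ is an oriented circle generating $H_1(Y)\cong\Z$, set $\A(Y)=H_1(Y,\mu;\Lambda)$. For a knot $K$ let $E_K$ be its exterior, let $M_K$ be its zero-framed surgery, and let $\A(K)=\A(M_K)$, with $\mu$ a meridian. For the first two kinds of ring $\A(K)$ is an Alexander module, and it carries the Blanchfield form. For the third it is the first homology of the $q$-fold branched cover $\Sigma_q(K)$, and it carries the linking form.

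By a \textbf{form} we mean a $\Lambda$-module $A$ of finite length, on which $1-t$ is invertible, together with a non-singular pairing $b$ of the corresponding kind for which $t$ is an isometry. Each $\A(K)$ is a form. Let $\ov A$ denote $A$ with the pairing $-b$. For a submodule $S\subset A$ we have $S^{\perp\perp}=S$, and the lengths of $S$ and $S^\perp$ add up to that of $A$. We call $S$ \textbf{isotropic} if $S\subset S^\perp$, a \textbf{Lagrangian} if $S=S^\perp$, and \textbf{non-degenerate} if $S\cap S^\perp=0$.

A \textbf{relation} $R:A\to B$ is a submodule of $\ov A\oplus B$. We identify a homomorphism with its graph. A relation has a converse $R^{-1}$, a domain $\dom R$ (its projection to $A$), and a kernel $\ker R=\{x\mid(x,0)\in R\}$. Relations are composed in the usual way, and
\begin{equation}\label{eq:RR}
R^{-1}\circ R=\{(x,y)\mid x,y\in\dom R,\ x-y\in\ker R\}.
\end{equation}
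Composition is a special case of \textbf{contraction}, which takes a submodule $S\subset A\oplus\ov B\oplus B$ to
$$
c(S)=\{x\in A\mid (x,y,y)\in S\text{ for some }y\}.
$$
If $I=\{(0,y,y)\}$ then $A=I^\perp/I$ and $c(S)=((S\cap I^\perp)+I)/I$. By the modular law, $((S\cap I^\perp)+I)^\perp=(S^\perp\cap I^\perp)+I$. Hence
\begin{equation}\label{eq:contract}
c(S)^\perp=c(S^\perp).
\end{equation}
In particular a composition of Lagrangian relations is Lagrangian.

\begin{defn}\label{def:system}
Consider a collection of forms that is closed under $\oplus$ and under $A\mapsto\ov A$. A \textbf{system} is a choice of distinguished submodules of these forms such that
\begin{itemize}
\item[1.] a direct sum of distinguished submodules is distinguished, and reordering the summands of a form preserves distinguished submodules;
\item[2.] $A$ and $\ov A$ have the same distinguished submodules;
\item[3.] a contraction of a distinguished submodule is distinguished;
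\item[4.] the graphs of $1:A\to A$ and $t:A\to A$ are distinguished.
\end{itemize}
\end{defn}

In a system, sums, converses and compositions of distinguished relations are distinguished. So is the image of a distinguished submodule under a distinguished relation. An arbitrary isometry need not preserve distinguished submodules.

\subsection{The Lagrangians of Slice Disks}

An $\boldsymbol{(n)}$\textbf{-solution} for $K$ is a compact, connected, oriented, smooth $4$-manifold $W$ with boundary $M_K$ that has the following properties \cite{COT}\cite[Section 3]{CHL3}. The map $H_1(M_K)\to H_1(W)$ is an isomorphism. The group $H_2(W)$ has a basis of embedded surfaces $L_i,D_i$ with trivial normal bundles, whose only intersections are a single transverse point of each $L_i\cap D_i$. The fundamental groups of these surfaces map into the derived subgroup $\pi_1(W)^{(n)}$. If moreover each $\pi_1(L_i)$ maps into $\pi_1(W)^{(n+1)}$, then $W$ is an $\boldsymbol{(n.5)}$\textbf{-solution}. The knots having an $(h)$-solution form $\F_h$.

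We treat two settings together. In the first, $\Lambda$ is any of the rings above, and a \textbf{filling} of $K$ is the exterior of a slice disk. In the second, $\Lambda=\Q[t^{\pm1}]$, a number $h\geq1$ in $\frac12\Z$ is fixed, and a filling is an $(h)$-solution. In both, the kernel
$$
P(W)=\ker\big(\A(K)\to\A(W)\big)
$$
of a filling $W$ is a Lagrangian \cite{Ke}\cite{CG}\cite[Theorem 4.4]{COT}.

Let $X=(\pm K_1,\dots,\pm K_r)$ be a finite list of knots with signs. Let $\A(X)$ be the direct sum of the forms $\A(K_i)$ or $\ov{\A(K_i)}$, according to the signs. This is the form of the connected sum $\#X$. Here $M_{-K}=-M_K$, and we identify $\A(-K)$ with $\ov{\A(K)}$ by \emph{minus} the identity map. With this convention the standard ribbon disk for $-K\#K$, whose exterior is $E_K\times[0,1]$, induces the map $(y,y')\mapsto y'-y$. A Lagrangian of $\A(X)$ is \textbf{realized} if it equals $P(W)$ for some filling $W$ of $\#X$.

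\begin{prop}\label{prop:realized}
The realized Lagrangians of the forms $\A(X)$ are a system.
\end{prop}

\begin{proof}
Each summand of $\#X$ is a knotted arc in a ball. Rotate this ball through a full turn about the axis through the ends of the arc, and damp the rotation out across a collar. The result is a diffeomorphism of $(S^3,\#X)$ that conjugates loops in the ball by a meridian. It acts by $t^{\pm1}$ on that summand of $\A(X)$ and trivially on the others. So these automorphisms preserve realized Lagrangians, and choices of base paths do not matter. The standard ribbon disk realizes the graph of $1$, and hence the graph of $t$ is realized too.

Sliding one ball along the knot through the next interchanges two summands of $\A(X)$, up to powers of $t$. Gluing fillings $W$ and $W'$ along tubular neighborhoods of meridians in their boundaries gives a filling of the connected sum, with module $\A(W)\oplus\A(W')$. This proves (1) and (4). Reversing the orientation of a filling proves (2).

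For (3) it suffices to contract one knot $J$ at a time. Let $W$ be a filling of $(\#X)\#-J\#J$. The standard ribbon disk gives a concordance from this knot to $\#X$. Zero-framed surgery along the concordance gives a homology cobordism $U$ with $\A(U)=\A(X)\oplus\A(J)$. Its two ends induce the maps $(x,y,y')\mapsto(x,y'-y)$ and $x\mapsto(x,0)$. Then $W\cup U$ is a filling of $\#X$. By the Mayer-Vietoris sequence, $x\in P(W\cup U)$ if and only if $(x,0)$ is the image of an element of $P(W)$. Thus $P(W\cup U)=c(P(W))$.
\end{proof}

\subsection{The Subgroups $\N$ and $\N_h$}

\begin{defn}\label{def:negligible}
In either setting, a knot $K$ is \textbf{negligible} if $-K\#K$ has a filling $W$ such that
$$
P(W)=P\oplus P\subset\ov{\A(K)}\oplus\A(K)
$$
for some submodule $P$. Let $\boldsymbol{\N^\Lambda}$ be the set of negligible knots in the first setting, and let $\boldsymbol{\N_h}$ be the set of negligible knots in the second. Put
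$$
\N=\bigcap_\Lambda\N^\Lambda,\qquad \N_\infty=\N^{\Q[t^{\pm1}]}.
$$
\end{defn}

The submodule $P$ is necessarily a Lagrangian, and a knot whose rational Blanchfield form has a Lagrangian is algebraically slice \cite{Ke}\cite{Le}. Hence
$$
\N\subset\N_\infty\subset\N_h\qquad\text{and}\qquad\F_h\subset\N_h\subset\F_{0.5}.
$$

\begin{lem}\label{lem:coprime}
Suppose $1\leq h\leq\infty$. If $K\#J\in\N_h$, and the Alexander polynomials of $K$ and $J$ are coprime, then $K\in\N_h$.
\end{lem}

\begin{proof}
By coprimality the submodule $P$ for $K\#J$ has the form $P_K\oplus P_J$. So, with $X=(J,-K,-J)$, some $P_K\oplus Q\subset\A(K)\oplus\A(X)$ is realized. View this as a relation and compose it with its converse. By \eqref{eq:RR}, $P_K\oplus P_K$ is realized.
\end{proof}

\section{Higher-order Blanchfield forms and signature defects}\label{sec:obstructions}

This section reviews the obstructions of \cite{COT}. Let $\G$ be a poly-(torsion-free abelian) group, abbreviated PTFA. Then $\Q\G$ is an Ore domain, with a skew field of fractions $\K$. By a \textbf{localization} of $\Q\G$ we mean a ring $\R=\Q\G S^{-1}\subset\K$, where $S$ is a right divisor set closed under the involution. The case $\R=\Q\G$ is allowed.

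Let $M=M_K$ and let $\phi:\pi_1(M)\to\G$ be non-trivial, so that it is non-trivial on the meridian. Then $H_*(M;\K)=0$ \cite[Section 2]{COT}. So for each $x\in H_1(M;\R)$ there is a unique class $c_x\in H^1(M;\K/\R)$ whose Bockstein is Poincar\'e dual to $x$. The \textbf{Blanchfield form} is $\Bl(x,y)=c_x(y)$. The class $c_x$ also determines, up to conjugacy, a lift
$$
\phi_x:\pi_1(M)\to(\K/\R)\rtimes\G
$$
of $\phi$ \cite[Section 3]{COT}. An element $g\in\ker\phi$ has a homology class $[g]\in H_1(M;\R)$.

If $(M,\phi)$ bounds a spin $4$-manifold $Y$ over $\G$, then the intersection form on $H_2(Y;\K)$ defines the \textbf{Witt invariant} $w(M,\phi)\in L^0(\K)/L^0(\Z\G)$. The \textbf{von Neumann $\boldsymbol{\rho}$-invariant} is the signature defect $\rho(M,\phi)=\sigma^{(2)}_\G(Y)-\sigma(Y)$. For the abelianization it is the average $\rho_0(K)$ of the Levine-Tristram signatures.

The universal groups of \cite{COT} are $\G^U_0=\Z$ and $\G^U_{k+1}=(\K_k/\R_k)\rtimes\G_k^U$. Here $\R_k$ is the principal ideal domain obtained from $\Q\G_k^U$ by inverting the non-zero elements of the group ring of the commutator subgroup. Note that $(\G^U_k)^{(k+1)}=1$.

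\begin{defn}\label{def:vanish}
Let $0\leq n\leq\infty$. The \textbf{obstructions of order $\boldsymbol{n}$ vanish} for $K$ if there is a set $\Phi$ of non-trivial homomorphisms $\pi_1(M)\to\G^U_k$, $k\leq n$, containing the abelianization, such that
\begin{itemize}
\item[1.] $w(M,\phi)=0$ and $\rho(M,\phi)=0$ for each $\phi\in\Phi$;
\item[2.] for each $\phi\in\Phi$ with $k<n$ there is a submodule $P=P^\perp$ of $H_1(M;\R_k)$ such that $\phi_x\in\Phi$ for all $x\in P$.
\end{itemize}
\end{defn}

They vanish for $K\in\F_{n.5}$ by \cite[Theorem 4.6]{COT}. Similarly, the \textbf{Casson-Gordon invariants vanish} for $K$ if, for each prime power $q$, there is a Lagrangian of $H_1(\Sigma_q(K))$ such that $\tau(K,\chi)=0$ in $L^0(\mathbb{C}(t))\otimes\Q$ for every character $\chi$ of prime power order that vanishes on it.

The following facts are needed only for the examples in Theorem~\ref{thm:examples}.

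\begin{prop}\label{prop:infection}
Suppose $K$ is obtained from a knot $R$ by infection using a knot $J$, so that $E_J\subset M_K$. Suppose $\phi$ has abelian image on $\pi_1(E_J)$, and let $g$ be the image of the meridian of $J$.
\begin{itemize}
\item[1.] If $g\neq1$ then, on the image of the rational Alexander module of $J$, the form $\Bl$ is obtained from the classical Blanchfield form of $J$ by setting $t=g$ \cite{Lei}\cite[Section 6]{CHL1}.
\item[2.] There is an induced $\phi_R:\pi_1(M_R)\to\G$. The difference $\rho(M_K,\phi)-\rho(M_R,\phi_R)$ is $\rho_0(J)$ if $g\neq1$, and is zero if $g=1$ \cite[Lemma 2.3]{CHL1}.
\item[3.] There is a bound on $|\rho(M_R,\phi_R)|$ that depends only on $R$ \cite{ChG}.
\end{itemize}
\end{prop}

\section{Statements of the main results and their consequences}\label{sec:statements}

Our results rest on a structure theorem and on vanishing theorems. The former uses nothing about slice disks beyond Proposition~\ref{prop:realized}.

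\begin{thm}\label{thm:structure}
In each setting of Section~\ref{sec:negligible}, the negligible knots form a subgroup of $\C$, and the quotient is a direct sum of cyclic groups of orders $2$, $4$ and $\infty$. If $\Lambda=\Q[t^{\pm1}]$ then the following also hold.
\begin{itemize}
\item[1.] If $4K$ is not negligible, there is a homomorphism $f:\C\to\Z$, zero on negligible knots, such that $f(K)\neq0$ and $|f(J)|\leq\frac12\deg\Delta_J$ for every knot $J$. In particular any knot concordant to $kK$ has genus at least $|k|$.
\item[2.] If no irreducible factor of $\Delta_K$ is symmetric, then $K$ does not have order $4$ in the quotient.
\item[3.] Suppose $K_1,\dots,K_r$ are algebraically slice knots of genus one, none of them negligible, whose sum is negligible. Then they can be arranged in pairs so that the sum of each pair is negligible.
\end{itemize}
\end{thm}

The next theorem provides, for a negligible knot, the towers of coefficient systems that are usually extracted from a slice disk. It allows arbitrary localizations, as do the methods of \cite{CHL2}\cite{CHL3}.

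\begin{thm}\label{thm:vanishing}
Suppose $K\in\N_h$, where $1\leq h\leq\infty$, and let $M=M_K$. There is a class of non-trivial homomorphisms from $\pi_1(M)$ to PTFA groups, called \textbf{admissible}, which contains the abelianization and has the following properties. Let $\phi:\pi_1(M)\to\G$ be admissible.
\begin{itemize}
\item[1.] If $\G^{(n+1)}=1$ and $n.5\leq h$, then $(M,\phi)$ bounds a spin $4$-manifold over $\G$ whose signature is zero and whose intersection form over $\K$ is metabolic. Thus $w(M,\phi)=0$ and $\rho(M,\phi)=0$.
\item[2.] If $\G^{(n)}=1$ and $n\leq h$, then for any localization $\R$ there is an isotropic submodule $P\subset H_1(M;\R)$ such that
\begin{itemize}
\item[(a)] $\phi_x$ is admissible for every $x\in P$;
\item[(b)] $P=P^\perp$ if $\R$ is a principal ideal domain;
\item[(c)] $\phi$ lifts to an admissible $\phi':\pi_1(M)\to\G'$, where $\G'\to\G$ has torsion-free abelian kernel, and
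$$
\ker\phi'=\{g\in\ker\phi\mid[g]\in P\}.
$$
\end{itemize}
\end{itemize}
\end{thm}

The other rings $\Lambda$ take care of the Casson-Gordon invariants, and of a final step with $\Z_p$ coefficients as in \cite{Cha}.

\begin{thm}\label{thm:CG}
Suppose $K\in\N$.
\begin{itemize}
\item[1.] The Casson-Gordon invariants vanish for $K$.
\item[2.] If $\phi:\pi_1(M)\to\G$ is admissible (for $h=\infty$) and $p$ is prime, then there is an isotropic $P\subset H_1(M;\Z_p\G)$ such that the $\rho$-invariant associated to the quotient of $\pi_1(M)$ by $\{g\in\ker\phi\mid[g]\in P\}$ is zero.
\end{itemize}
\end{thm}

Theorem~\ref{thm:structure} is proved in Section~\ref{sec:structure}, and Theorems~\ref{thm:vanishing} and~\ref{thm:CG} in Section~\ref{sec:vanishing}. In the rest of this section we take them for granted. We use the following observation here and in Section~\ref{sec:structure}.

\begin{lem}\label{lem:4G}
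An abelian group $G$ is a direct sum of cyclic groups of orders $2$, $4$ and $\infty$ if and only if $4G$ is free. In particular this property passes to subgroups.
\end{lem}

\begin{proof}
If $4G$ is free then the epimorphism $G\to4G$ splits. Its kernel is annihilated by $4$, so it is a direct sum of cyclic groups. The converse is clear.
\end{proof}

\begin{thm}\label{thm:main}
For some $0\leq c\leq\infty$,
$$
\C/\N\cong\Z^\infty\oplus\Z_2^\infty\oplus\Z_4^c .
$$
Every knot in $\N$ is algebraically slice, its Casson-Gordon invariants vanish, and its obstructions of order $\infty$ vanish. For $n\geq1$, the obstructions of order $n$ vanish for every knot in $\N_{n.5}$.
\end{thm}

\begin{proof}
Let $G=\C/\N$. Then $4G$ embeds in the product of the groups $4(\C/\N^\Lambda)$. These are countably many countable free abelian groups, by Theorem~\ref{thm:structure}. So $4G$ is a countable subgroup of a countable product of copies of $\Z$. Such a group is free by Specker's theorem \cite{Sp}, and Lemma~\ref{lem:4G} applies.

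Since $\N\subset\F_{0.5}$, the rank of $G$ is infinite by \eqref{eq:levine}. The negative amphichiral knots $\mathbb{E}^m$, $m\geq1$, of \cite[Section 2]{CHL3} have distinct irreducible Alexander polynomials $\Delta_m$. The exponents modulo two of the $\Delta_m$ in the Alexander polynomial define a retraction of $G$ onto the subgroup $\Z_2^\infty$ spanned by these knots. This gives the isomorphism.

For the remaining statements apply Theorems~\ref{thm:vanishing} and~\ref{thm:CG}, with $\Phi$ the set of admissible homomorphisms to the groups $\G_k^U$, $k\leq n$.
\end{proof}

\begin{cor}\label{cor:torsion}
Let $K$ be any knot and $k$ a positive integer.
\begin{itemize}
\item[1.] If $kK$ is slice then $\gcd(k,4)K\in\N$. In particular $\N$ contains every knot of odd order.
\item[2.] If $K$ is divisible in $\C$ by infinitely many integers then $4K\in\N$. If it is divisible by all powers of two then $K\in\N$.
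\item[3.] If $K\notin\N$ then a homomorphism from $\C$ to $\Z$ or $\Z_4$ is non-zero on $K$. If $4K\notin\N$ then a homomorphism $\C\to\Z$ is non-zero on $K$.
\item[4.] If $kK\in\F_{n.5}$, $n\geq 1$, then the obstructions of order $n$ vanish for $\gcd(k,4)K$. In particular they vanish for every knot of odd order in $\mathbb{G}_n$.
\end{itemize}
\end{cor}

\begin{proof}
These follow from the structure of $\C/\N$ and $\C/\N_{n.5}$, and from $\F_{n.5}\subset\N_{n.5}$.
\end{proof}

Lemma~\ref{lem:coprime} and Theorem~\ref{thm:main} also give the following. For $\rho$-invariants it was proved in \cite[Theorem 1.1]{KKK} under the additional hypothesis that $K\in\F_n$.

\begin{cor}
If $K\#J\in\F_{n.5}$, $n\geq1$, and $K$ and $J$ have coprime Alexander polynomials, then the obstructions of order $n$ vanish for $K$.
\end{cor}

Finally we check that our quotients are large at every depth. The knots, and the localization used to detect them, are taken from \cite{CHL3}.

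\begin{thm}\label{thm:examples}
For each $n\geq2$ the group $\F_n/(\F_n\cap\N_{n.5})$ is a direct sum of cyclic groups of orders $2$, $4$ and $\infty$, and it contains $\Z^\infty\oplus\Z_2^\infty$.
\end{thm}

\begin{proof}
The first claim follows from Theorem~\ref{thm:structure} and Lemma~\ref{lem:4G}. For the second we use the notation of \cite[Section 2]{CHL3}. Fix doubling operators $R^i_{\alpha_i}$, $1\leq i<n$, such that $\alpha_i$ generates the rational Alexander module of $R^i$ and this module is non-zero. Let $K^0$ have Arf invariant zero and put $K^i=R^i_{\alpha_i}(K^{i-1})$. Let $\mathfrak{R}^m=\mathbb{E}^m\#\mathbb{E}^m$, with infection curves $\eta_1,\eta_2$ in the first summand, and set
$$
K^n=\mathfrak{R}^m_{\eta_1,\eta_2}(K^{n-1},\ov{K^{n-1}}),\qquad J^n=\mathfrak{R}^m_{\eta_1,\eta_2}(K^{n-1},\text{unknot}).
$$
Both knots lie in $\F_n$, and $2K^n$ is slice \cite[Proposition 2.5]{CHL3}. We show that neither $K^n$ nor $4J^n$ lies in $\N_{n.5}$ if $|\rho_0(K^0)|$ is large. Then $K^n$ has order two, and $J^n$ has infinite order by Theorem~\ref{thm:structure}. Both have Alexander polynomial $\Delta_m^2$, so the subgroups obtained for different $m$ are independent by Lemma~\ref{lem:coprime}.

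Let $K$ be $K^n$ or $4J^n$, and suppose $K\in\N_{n.5}$. Starting from the abelianization $\phi_0$, use part (2c) of Theorem~\ref{thm:vanishing} to define $\phi_{k+1}=\phi_k'$ for $k<n$. The target $\G_k$ of $\phi_k$ satisfies $\G_k^{(k+1)}=1$. We take $\R=\Q\G_k$ at each step, with one exception described below.

Each copy of $\eta_1$ gives nested knot exteriors $E_{K^{n-1}}\supset\dots\supset E_{K^0}$ in $M_K$. Let $G_k=\pi_1(E_{K^{n-k}})$, with meridian $\mu_k$. Then $\mu_1=\eta_1$, the group $G_{k+1}$ maps into $[G_k,G_k]$, and $\mu_{k+1}$ generates the rational Alexander module of $K^{n-k}$. Since $G_k$ maps into $\pi_1(M_K)^{(k)}$, the group $\phi_k(G_k)$ is abelian.

We claim that $g_k=\phi_k(\mu_k)\neq1$. The rational Alexander module of $\mathbb{E}^m$ is irreducible and non-degenerate, so it meets any isotropic submodule in zero. This proves the claim for $k=1$. Suppose $g_k\neq1$, and let $p$ be the Alexander polynomial of $R^{n-k}$. By Proposition~\ref{prop:infection}, $\Bl(\mu_{k+1},\mu_{k+1})=r(g_k)/p(g_k)$ for some $r$ coprime to $p$. This is non-zero unless $p(g_k)$ is a unit of $\R$, and $p(g_k)$ is not a unit of $\Q\G_k$. So $[\mu_{k+1}]\notin P$, and $g_{k+1}\neq1$.

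The exception is the step $k=1$ for $K=K^n$. Let $p$ be the Alexander polynomial of $R^{n-1}$, normalized so that $p(t)=p(t^{-1})$. Let $H$ be the abelian kernel of $\G_1\to\Z$, and let $b_j\in H$ be the image of $t^j\eta_2$. Invert the multiplicative set $S$ generated by the $p(b_j)$. It is a $\G_1$-invariant subset of $\Q H$, hence a right divisor set \cite[Proposition 4.1]{CHL2}. If $p(g_1)$ became a unit, it would divide an element of $S$ in $\Q H$. Comparing Newton polytopes, $g_1$ would then be parallel to some $b_j$. But $\eta_1$ and $t^j\eta_2$ are linearly independent in the Alexander module of $\mathbb{E}^m$ \cite[Lemma 7.8]{CHL3}, and so, as above, are their images in $H$. Thus the claim still holds. On the other hand, this localization annihilates the Alexander module of $\ov{K^{n-1}}$. So $\phi_2$ is trivial on the group of $\ov{K^{n-2}}$. Since $\ker\phi_{k+1}\supset[\ker\phi_k,\ker\phi_k]$, it follows that $\phi_n$ is trivial on the group of $\ov{K^0}$.

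Let $R$ be the knot that results from $K$ when $K^0$ is replaced by the unknot. By Theorem~\ref{thm:vanishing} and Proposition~\ref{prop:infection},
$$
0=\rho(M_K,\phi_n)=\rho(M_R,\phi_R)+\epsilon\,\rho_0(K^0),\qquad\epsilon=1\text{ or }4.
$$
The first term on the right is bounded independently of $K^0$. This is a contradiction for large $|\rho_0(K^0)|$.
\end{proof}

\section{Proof of Theorem~\ref{thm:structure}}\label{sec:structure}

There are four steps. We enlarge the system of realized Lagrangians to a system that also contains submodules which are not Lagrangian. We embed the quotient of $\C$ by the negligible knots in a Witt group $\W$ made from this system. We show that $\W$ is generated by simple objects. Finally we find all relations among the simple objects.

\subsection{Definable Submodules}

For a form $A$ define
$$
\Theta:A\times A\to A\times A,\qquad\Theta(u,v)=(u+v,u+tv).
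$$
Since $A$ has finite length, $1-t$ is invertible on every submodule and quotient of $A$. So $\Theta$ is an automorphism, and $\Theta(U\times U)=U\times U$ for every submodule $U$.

\begin{defn}\label{def:definable}
The \textbf{twist} of a submodule $S\subset A$ is the relation
$$
T(S)=\Theta(S\times S^\perp)=\{(u+v,u+tv)\mid u\in S,\ v\in S^\perp\}\subset\ov A\oplus A .
$$
A submodule $S\subset\A(X)$ is \textbf{definable} if $T(S)$ is realized.
\end{defn}

If $S$ is non-degenerate then $T(S)$ is the isometry that is $1$ on $S$ and $t$ on $S^\perp$. If $S$ is a Lagrangian then $T(S)=S\oplus S$. Therefore
\begin{equation}\label{eq:negligible}
K\text{ is negligible}\iff\A(K)\text{ has a definable Lagrangian}.
\end{equation}

\begin{lem}\label{lem:definable}
Realized Lagrangians are definable. The definable submodules satisfy (1)--(4) of Definition~\ref{def:system}, and also the following.
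\begin{itemize}
\item[5.] The submodules $0$ and $A$ of $A$ are definable.
\item[6.] If $S$ is definable then so are $S^\perp$ and $T(S)$.
\end{itemize}
\end{lem}

\begin{proof}
If the Lagrangian $S$ is realized then so is $T(S)=S\oplus S$. This proves the first statement. It implies (4) and the second half of (6). Properties (1) and (2) follow from the same properties of realized Lagrangians. Property (5) holds because $T(A)$ and $T(0)$ are the graphs of $1$ and $t$. The first half of (6) holds because
$$
t\circ T(S)^{-1}=\{(tv+u,tv+tu)\mid u\in S,\ v\in S^\perp\}=T(S^\perp).
$$

For (3), let $S\subset A\oplus\ov B\oplus B$ be definable. Both $u+v$ and $u+tv$ have equal $\ov B$- and $B$-coordinates if and only if both $u$ and $v$ do. So contracting $T(S)$, in its source and in its target, gives $\Theta(c(S)\times c(S^\perp))$. By \eqref{eq:contract} this is $T(c(S))$, which is therefore realized.
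\end{proof}

Property (5) is what we have gained. Given a definable submodule of a direct sum, we may \emph{set a coordinate equal to zero} or \emph{forget a coordinate}, and the result is definable. In particular the kernel and the domain of a definable relation are definable. By (6) the adjoint $f^*$ of a definable homomorphism $f$ is definable, since the orthogonal complement of the graph of $f$ is $\{(f^*y,y)\}$. We do not claim that sums or intersections of definable submodules of a single form are definable.

\subsection{The Witt Group}

For a submodule $U\subset\A(X)$, put $V=U\cap U^\perp$ and
$$
e_U=\{(x,y)\mid x,y\in U,\ x-y\in V\}.
$$
If the relation $e_U$ is definable, we call the form $U/V$ an \textbf{object}. The pair $(X,U)$ is regarded as part of the object. Each $\A(X)$ is an object, and objects are closed under $\oplus$ and $A\mapsto\ov A$. A submodule $S$ of an object $U/V$ is \textbf{definable} if its preimage $\widetilde S\subset U$ is definable in $\A(X)$.

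\begin{lem}\label{lem:objects}
Properties (1)--(6) hold for the definable submodules of objects. If $A$ is an object, $U'\subset A$, and $e_{U'}$ is definable, then $U'/(U'\cap U'^\perp)$ is an object.
\end{lem}

\begin{proof}
Taking preimages commutes with sums, reordering, change of sign and contraction, which gives (1)--(3). The preimages of the graphs of $1$ and $t$ are $e_U$ and $t\circ e_U$. The preimages of $0$ and $U/V$ are $\ker e_U$ and $\dom e_U$. This gives (4) and (5).

The image of a submodule $Q$ under $e_U$ is $(Q\cap U)+V$. The preimage of $S^\perp$ is $\widetilde S^\perp\cap U$, which is the image of $\widetilde S^\perp$ under $e_U$. The preimage of $T(S)$ is
$$
\Theta\big(\widetilde S\times(\widetilde S^\perp\cap U)\big)=T(\widetilde S)\cap(U\times U),
$$
which is the image of $T(\widetilde S)$ under $e_U\oplus e_U$. This gives (6). The last statement holds because the preimage of $e_{U'}$ is $e_{\widetilde{U'}}$.
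\end{proof}

Call two objects equivalent if there is a definable Lagrangian relation between them. By (1)--(4) and \eqref{eq:contract} this is an equivalence relation, and the classes form an abelian group $\boldsymbol{\W}$ under $\oplus$. We have $-[A]=[\ov A]$, and $[A]=0$ if and only if $A$ has a definable Lagrangian. If $\#X$ is slice then $[\A(X)]=0$. Hence
$$
\C\to\W,\qquad K\mapsto[\A(K)],
$$
is a homomorphism. By \eqref{eq:negligible} its kernel consists exactly of the negligible knots. So these form a subgroup. By Lemma~\ref{lem:4G}, the main assertion of Theorem~\ref{thm:structure} will follow once we show that $4\W$ is free.

\subsection{Simple Objects}

An object is \textbf{anisotropic} if all of its definable submodules are non-degenerate. A non-zero anisotropic object $A$ is \textbf{simple} if, for every definable relation $R$ from $A$ to any object,
$$
\text{either}\quad\ker R=\dom R,\quad\text{or}\quad\ker R=0\text{ and }\dom R=A.
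$$
If $A$ is simple then so is $\ov A$. A definable homomorphism between simple objects is zero or an isomorphism, as one sees by applying the definition to it and to its converse.

\begin{prop}\label{prop:simple}
For every object $A$ there are simple objects $B_1,\dots,B_r$ with $[A]=\sum[B_i]$. The $B_i$ are subquotients of $A$, and their total length is at most that of $A$.
\end{prop}

\begin{proof}
We use induction on the length of $A$. Suppose first that $A$ has a definable submodule $S$ with $I=S\cap S^\perp\neq0$. Then $I=\ker T(S)$ is definable. The relation $T(I)$ has kernel $I$ and domain $I^\perp$, so $e_{I^\perp}=T(I)^{-1}\circ T(I)$ is definable. Thus $I^\perp/I$ is an object, shorter than $A$. The relation $e_{I^\perp}$ is the preimage of a Lagrangian relation $A\to I^\perp/I$, so $[A]=[I^\perp/I]$.

Now suppose $A$ is non-zero and anisotropic but not simple. Choose a relation $R$ that violates the definition. Since $\ker R\subset\dom R$ are both non-degenerate, there is an orthogonal decomposition
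$$
A=F\oplus C\oplus F',\qquad F=\ker R,\quad F\oplus C=\dom R,
$$
in which $0\neq C\neq A$. We must show that $C$ and $C^\perp=F\oplus F'$ are objects. Consider the definable submodule $e=R^{-1}\circ R$ of $\ov A\oplus A$. By \eqref{eq:RR},
$$
e=(F\times F)\oplus e_C,\qquad e^\perp=e_C\oplus(F'\times F'),
$$
where $e_C$ is the diagonal of $C$. Let $g$ be the isometry of $C^\perp$ that is $1$ on $F$ and $t$ on $F'$. Then
$$
T(e)=\{(c+w_1,\ c+w_2,\ c'+gw_1,\ c'+gw_2)\mid c,c'\in C,\ w_1,w_2\in C^\perp\},
$$
and this is definable in $A\oplus\ov A\oplus\ov A\oplus A$ by (6). Setting the last coordinate to zero shows that
$$
L=\{(c+w,\ c,\ gw)\mid c\in C,\ w\in C^\perp\}\subset A\oplus\ov A\oplus\ov A
$$
is definable. Setting the third coordinate of $L$ to zero gives $e_C$. Setting the second to zero gives the graph of $g$, and composing this with its converse gives $e_{C^\perp}$. So $C$ and $C^\perp$ are objects, both shorter than $A$. Finally $L$ is a definable Lagrangian of $A\oplus\ov C\oplus\ov{C^\perp}$, so $[A]=[C]+[C^\perp]$.
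\end{proof}

\subsection{The Relations Among Simple Objects}

\begin{lem}\label{lem:matrix}
Let $L$ be a definable Lagrangian of $B_1\oplus\dots\oplus B_r$, where the $B_i$ are simple. Then there is a set of indices $I$ such that
$$
L=\Big\{(x_1,\dots,x_r)\ \Big|\ x_j=\sum_{i\in I}f_{ji}(x_i)\text{ for all }j\notin I\Big\},
$$
where each $f_{ji}:\ov{B_i}\to B_j$ is zero or a definable isomorphism. The matrix $(f_{ji})$ has no zero row and no zero column.
\end{lem}

\begin{proof}
The submodule $L\cap B_i$ is definable and isotropic, so it is zero. The projection of $L$ to $B_i$ is its orthogonal complement, so it is all of $B_i$.

For a set of indices $E$ not containing $i$, let $C_i(E)\subset B_i$ consist of the $i^{th}$ coordinates of those elements of $L$ that are supported on $E\cup\{i\}$. We claim that $C_i(E)$ is $0$ or $B_i$. We have $C_i(\emptyset)=0$. Given $j\notin E\cup\{i\}$, set the coordinates outside $E\cup\{i,j\}$ to zero and forget those in $E$. The result is a definable relation $\ov{B_i}\to B_j$ with kernel $C_i(E)$ and domain $C_i(E\cup\{j\})$. By simplicity, $C_i(E\cup\{j\})$ is $C_i(E)$ or $B_i$. The claim follows by induction.

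Let $I$ be the set of $i$ with $C_i(\{1,\dots,i-1\})=B_i$. The filtration of $L$ by the submodules $L\cap(B_1\oplus\dots\oplus B_i)$ has successive quotients $C_i(\{1,\dots,i-1\})$. So the projection $L\to\bigoplus_{i\in I}B_i$ is an isomorphism on successive quotients, and hence an isomorphism. Thus $L$ is the graph of a matrix $(f_{ji})$. Each entry is obtained from $L$ by setting some coordinates to zero and forgetting others, so it is definable. The last statement follows from the first paragraph.
\end{proof}

\begin{defn}
A simple object $B$ is \textbf{additive} if the addition map $B\oplus B\to B$ is definable. Equivalently, its adjoint, the diagonal map $B\to B\oplus B$, is definable.
\end{defn}

Additivity is preserved by definable isomorphisms and by $B\mapsto\ov B$. Suppose $B$ is additive. The image of the diagonal map and the kernel of addition are definable submodules of $B\oplus B$. They are the graphs of $1$ and $-1$, regarded as maps $\ov B\to B$. So $\ov B$ is definably isomorphic to $B$, and $-1:B\to B$ is definable.

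Let $\W_0\subset\W$ be generated by the simple objects that are not additive. For each definable isomorphism class $\beta$ of additive objects, let $\W_\beta$ be generated by the objects in $\beta$. Every element of one of these subgroups is represented by a direct sum of its generators. The matrix of Lemma~\ref{lem:matrix} has no non-zero entry joining generators of different subgroups. So $L$ is a direct sum of definable Lagrangians, one for each subgroup. Together with Proposition~\ref{prop:simple} this gives
\begin{equation}\label{eq:decomp}
\W=\W_0\oplus\bigoplus_\beta\W_\beta .
\end{equation}

\begin{prop}\label{prop:nonadditive}
If no $B_i$ is additive, then every definable Lagrangian of $B_1\oplus\dots\oplus B_r$ is a direct sum of graphs of definable isometries $\ov{B_i}\to B_j$. Consequently $\W_0$ is a direct sum of copies of $\Z$ and $\Z_2$.
\end{prop}

\begin{proof}
Suppose a row of the matrix has two non-zero entries $f_{ji}$ and $f_{ji'}$. Then the map $(x,x')\mapsto f_{ji}(x)+f_{ji'}(x')$ is definable. Composing it with $f_{ji}^{-1}\oplus f_{ji'}^{-1}$ shows that $B_j$ is additive. In the same way, two non-zero entries in column $i$ make the diagonal map of $\ov{B_i}$ definable. So each row and each column has exactly one non-zero entry. These entries are isometries because $L$ is isotropic.

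It follows that $\W_0$ is presented by the definable isometry classes of non-additive simple objects, subject only to the relations $[B]+[\ov B]=0$. Each pair $\{B,\ov B\}$ contributes $\Z_2$ if its members are definably isometric, and $\Z$ otherwise.
\end{proof}

\begin{prop}\label{prop:additive}
Each $4\W_\beta$ is free of finite rank. It is zero unless $\Lambda=\Q[t^{\pm1}]$.
\end{prop}

\begin{proof}
Fix $B\in\beta$, and let $\D$ be the set of definable endomorphisms of $B$. It is closed under composition, negatives and adjoints. It is closed under sums, because $f+g$ is the composition of the diagonal map, $f\oplus g$, and addition. Its non-zero elements have definable inverses. So $\D$ is a division ring with involution, and $t$ is a central element with $t^*=t^{-1}$. For the same reasons, every matrix over $\D$ gives a definable map $B^s\to B^r$.

Given $B_1,\dots,B_r\in\beta$, choose definable isomorphisms $g_i:B\to B_i$ and put $d_i=g_i^*g_i\in\D$. The $g_i$ identify $\bigoplus B_i$ with $B^r$, carrying the pairing $\sum b(d_ix_i,y_i)$. Let $\lambda$ be the diagonal Hermitian form $\langle d_1,\dots,d_r\rangle$ over $\D$. We claim that
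\begin{equation}\label{eq:metabolic}
\textstyle\bigoplus B_i\text{ has a definable Lagrangian}\iff\lambda\text{ is metabolic}.
\end{equation}
By Lemma~\ref{lem:matrix}, a definable Lagrangian is the image of an $r\times s$ matrix $F$ over $\D$ of rank $s$. Conversely, any such matrix has a left inverse, so its image is a definable submodule isomorphic to $B^s$. This image is a Lagrangian exactly when $r=2s$ and $F^*\lambda F=0$. This proves \eqref{eq:metabolic}.

If $\Lambda\neq\Q[t^{\pm1}]$ then $B$ is finite, so $\D$ has positive characteristic. Choose $a,a'$ in the prime field with $a^2+a'^2=-1$. The graph of $\left(\begin{smallmatrix}a&a'\\-a'&a\end{smallmatrix}\right)$ is a metabolizer of $\langle d,d,d,d\rangle$. Hence $4\W_\beta=0$.

If $\Lambda=\Q[t^{\pm1}]$ then $\D$ is a finite-dimensional division algebra over $\Q$. Alexander polynomials do not vanish at $\pm1$, so $t^*\neq t$. Thus the involution is non-trivial on the center $E$ of $\D$. Let $E_0\subset E$ be the fixed field. We use Landherr's theorem \cite[Chapter 10, Section 6]{Sch}: non-singular Hermitian forms over such a $\D$ are classified by their rank, their determinant in $E_0^\times/N_{E/E_0}(E^\times)$, and their signatures at the real places of $E_0$ that do not split in $E$. By \eqref{eq:metabolic} these finitely many signatures define a homomorphism $\sigma:\W_\beta\to\Z^\ell$. If the signatures of $\lambda$ vanish, then the sum of four copies of $\lambda$ has rank $4r$, trivial determinant and zero signatures. The hyperbolic form of rank $4r$ has the same invariants. So $4\ker\sigma=0$ by \eqref{eq:metabolic}, and $\sigma$ is injective on $4\W_\beta$.
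\end{proof}

By \eqref{eq:decomp} and Propositions~\ref{prop:nonadditive} and~\ref{prop:additive}, the group $4\W$ is free. It remains to prove statements (1)--(3) of Theorem~\ref{thm:structure}, so let $\Lambda=\Q[t^{\pm1}]$.

For (1), suppose $4[\A(K)]\neq0$. Then $[\A(K)]$ is detected either by the projection to a summand $\Z$ of $\W_0$, or by a signature on some $\W_\beta$. Call this homomorphism $f$. By Proposition~\ref{prop:simple} it is enough to show that $|f(B)|\leq\frac12\dim_\Q B$ for simple $B$. In the first case $|f(B)|\leq1$, and $\dim_\Q B\geq2$ because $t^2-1$ is invertible on $B$. In the second case $|f(B)|$ is at most the degree $k$ of $\D$ over $E$, for $B\in\beta$, and $2k\leq\dim_\Q\D\leq\dim_\Q B$.

For (2), note that on an additive object $t$ generates a field that is preserved by the involution. So its minimal polynomial is irreducible and symmetric. Under the hypothesis of (2), no subquotient of $\A(K)$ is additive. Hence $[\A(K)]$ lies in $\W_0$, which has no element of order four.

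For (3), each $\A(K_i)$ is non-zero since $K_i$ is not negligible. Its order is therefore $(at-(a+1))((a+1)t-a)$ for some $a\geq1$. It has exactly two proper non-zero submodules, both Lagrangians, and neither is definable. So $\A(K_i)$ is simple. It is not additive, by the previous paragraph. Now apply Proposition~\ref{prop:nonadditive}. This completes the proof of Theorem~\ref{thm:structure}.\qed

\section{Proofs of Theorems~\ref{thm:vanishing} and~\ref{thm:CG}}\label{sec:vanishing}

We regard a filling of $-K\#K$ as a cobordism from $M=M_K$ to itself, and stack copies of it. Each additional copy lets us extend a coefficient system one step further while keeping it abelian at the far end.

\subsection{The Cobordisms}

Let $K\in\N_h$, and let $W$ be a filling of $-K\#K$ with $P(W)=P_0\oplus P_0$. The boundary of $W$ is $-E_K\cup(T^2\times[0,1])\cup E_K$. Attach $S^1\times D^2\times[0,1]$ along $T^2\times[0,1]$ so that the longitude of $K$ bounds a disk. The result is a cobordism $Z$ from $M$ to $M$. The longitude lies in the second derived subgroup, so $\A(Z)=\A(W)$. Hence
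\begin{equation}\label{eq:split}
\ker\big(\A(M)\oplus\A(M)\to\A(Z)\big)=P_0\oplus P_0 .
\end{equation}
Let $Z_k$ be the union of $k\geq1$ copies of $Z$, glued end to end. Denote its near end by $M$ and its far end by $M_k$.

\begin{defn}\label{def:admissible}
A non-trivial homomorphism $\phi$ from $\pi_1(M)$ to a PTFA group is \textbf{admissible} if, for some $k$, it extends to a homomorphism $\psi$ on $\pi_1(Z_k)$ that has abelian image on $\pi_1(M_k)$.
\end{defn}

The abelianization is admissible. The meridians of all the copies of $M$ are freely homotopic in $Z_k$, so $\psi$ sends each of them to an element of infinite order. In particular $\psi|_{M_k}$ is the abelianization followed by an embedding $\Z\hookrightarrow\G$.

Let $Y=Z_k$, and let $\psi:\pi_1(Y)\to\G$ be any homomorphism to a PTFA group that is non-trivial on the meridian. The meridian, the tori, the solid tori and the copies of $M$ are all acyclic over $\K$. So $H_2(Y;\K)$ is the orthogonal direct sum of the spaces $H_2(W;\K)$, one for each copy of $W$. We have $H_i(W;\K)=0$ for $i\leq1$ by \cite[Section 2]{COT}, and for $i\geq3$ by duality. Therefore
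\begin{equation}\label{eq:rank}
\dim_\K H_2(W;\K)=\chi(W)=\operatorname{rank}H_2(W).
\end{equation}

The next lemma is the usual duality argument of \cite[Theorem 4.4]{COT}. We include it because $\partial Y$ is disconnected and $\R$ is arbitrary. We suppress signs.

\begin{lem}\label{lem:duality}
Suppose $\G^{(n)}=1$ and $n\leq h$. Let $Q$ be the kernel of $H_1(\partial Y;\R)\to H_1(Y;\R)$. Then $x\in Q$ if and only if $c_x$ extends to a class in $H^1(Y;\K/\R)$. Consequently $Q\subset Q^\perp$, with equality if $\R$ is a principal ideal domain.
\end{lem}

\begin{proof}
If $c_x$ extends to $c$, then the Poincar\'e dual of the Bockstein of $c$ is a class in $H_2(Y,\partial Y;\R)$ with boundary $x$. So $x\in Q$.

Conversely, let $x=\partial u$ with $u\in H_2(Y,\partial Y;\R)$. The surfaces $L_i,D_i$ in the copies of $W$ lift to the $\G$-cover (there are none if $h=\infty$). Their intersection matrix is invertible over $\Z\G$. So by \eqref{eq:rank} they form a basis of $H_2(Y;\K)$. After subtracting from $u$ an $\R$-linear combination of these surfaces, we may assume that $u$ pairs trivially with all of them. Then $u$ vanishes in $H_2(Y,\partial Y;\K)$. Hence its Poincar\'e dual is the Bockstein of some $c\in H^1(Y;\K/\R)$, and $c$ restricts to $c_x$.

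A class that extends over $Y$ vanishes on $Q$, so $Q\subset Q^\perp$. If $\R$ is a principal ideal domain then $\K/\R$ is injective, and $H^1(-;\K/\R)=\operatorname{Hom}(H_1(-;\R),\K/\R)$. In that case $c_x$ extends whenever it vanishes on $Q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:vanishing}}

Let $\phi$ be admissible, with extension $\psi$ over $Z_k$.

For (1), recall that $K$ is algebraically slice, so it has a $(0.5)$-solution $V$ \cite[Remark 1.3]{COT}. Glue $V$ to $Z_k$ along $M_k$. Since $\psi|_{M_k}$ factors through $H_1(M_k)=H_1(V)$, the homomorphism $\psi$ extends over $V$. The manifold $Z_k\cup V$ is spin, has boundary $M$, and has signature zero. Its intersection form over $\K$ is the orthogonal sum of those of $V$ and of the copies of $W$. By the proof of \cite[Theorem 4.2]{COT}, an $(m.5)$-solution has metabolic intersection form over $\K$ for any PTFA coefficient system that is non-trivial on the meridian and trivial on the $(m+1)^{st}$ derived subgroup. This applies to $V$ with $m=0$, and to each copy of $W$ with $m=n$.

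For (2), add one more copy $Z'$ of $Z$ to form $Y=Z_{k+1}$, and extend $\psi$ over $Z'$ through $H_1(Z')=\Z$. The ring $\R$ is flat over $\Q\G$, which is free over the group ring $\Q[t^{\pm1}]$ of $\psi(\pi_1(Z'))$. So by \eqref{eq:split} the kernel of
$$
H_1(M_k;\R)\oplus H_1(M_{k+1};\R)\to H_1(Z';\R)
$$
is $(P_0\otimes\R)\oplus(P_0\otimes\R)$. Let $Q\subset H_1(M;\R)\oplus H_1(M_{k+1};\R)$ be as in Lemma~\ref{lem:duality}, and let $(x,z)\in Q$. By the Mayer-Vietoris sequence for $Y=Z_k\cup Z'$, there is a $y\in H_1(M_k;\R)$ such that $(y,z)$ dies in $Z'$. So $z\in P_0\otimes\R$, and therefore $(0,z)\in Q$. It follows that
\begin{equation}\label{eq:Qsplits}
Q=P\oplus(P_0\otimes\R)
\end{equation}
for some submodule $P\subset H_1(M;\R)$. By Lemma~\ref{lem:duality}, $P$ is isotropic, and $P=P^\perp$ if $\R$ is a principal ideal domain. This proves (b).

If $x\in P$ then $(x,0)\in Q$. So some $c\in H^1(Y;\K/\R)$ restricts to $c_x$ on $M$ and to zero on $M_{k+1}$. It determines a lift of $\psi$ to $(\K/\R)\rtimes\G$. This lift is conjugate to $\phi_x$ on $M$. On $M_{k+1}$ it is conjugate to $\psi$, so it is abelian there. This proves (a).

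For (c), let $H$ be the kernel of
$$
\ker\psi\longrightarrow\frac{H_1(Y;\R)}{\operatorname{im}H_1(M_{k+1};\R)},\qquad g\mapsto[g].
$$
It is normal in $\pi_1(Y)$, since conjugation corresponds to the module structure. Put $\G'=\pi_1(Y)/H$. The kernel of $\G'\to\G$ embeds in a rational vector space, so $\G'$ is PTFA. The commutator subgroup of $\pi_1(M_{k+1})$ maps into $\ker\psi$, and hence into $H$. So the induced map $\phi':\pi_1(M)\to\G'$ is admissible. A class in $H_1(M;\R)$ maps into the image of $H_1(M_{k+1};\R)$ exactly when it is the first coordinate of an element of $Q$. By \eqref{eq:Qsplits} this means that it lies in $P$. So $\ker\phi'$ is as stated.\qed

\subsection{Proof of Theorem~\ref{thm:CG}}

For (1), fix $q$ and take a slice disk for $-K\#K$ whose kernel over $\Z[t]/(t^q-1)$ is $P\oplus P$. Let $\chi$ be a character of $H_1(\Sigma_q(K))$, of prime power order, that vanishes on $P$. Then $0\oplus\chi$ vanishes on the kernel of the disk, so $\tau(-K\#K,0\oplus\chi)=0$ by the theorem of Casson and Gordon \cite{CG}. The invariant $\tau$ is additive for connected sums of knots with characters, and it is zero for the trivial character on an algebraically slice knot \cite{Lit}. Hence $\tau(K,\chi)=0$.

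For (2), repeat the proof of part (2c) of Theorem~\ref{thm:vanishing} with $\R=\Z_p\G$, now building the last cobordism $Z'$ from a slice disk whose kernel over $\Z_p[t^{\pm1}]$ splits. The ring $\Z_p\G$ is an Ore domain, and PTFA groups lie in Strebel's class $D(\Z_p)$ \cite{St}. So the knot and disk exteriors, and hence $M$ and $Y$, are acyclic over its field of fractions, and Lemma~\ref{lem:duality} holds with the same proof. We obtain an isotropic $P$, and a homomorphism $\pi_1(Y)\to\G'$ that has the required kernel on $\pi_1(M)$ and infinite cyclic image on $\pi_1(M_{k+1})$. The group $\G'$ has an elementary abelian normal $p$-subgroup with PTFA quotient. Such a group is amenable and lies in $D(\Z_p)$, and for such groups the two ends of a homology cobordism have equal $\rho$-invariants \cite{CO}. Since $Y$ is a homology cobordism, the $\rho$-invariant in question equals $\rho_0(K)$. This is zero because $K$ is algebraically slice.\qed

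\end{document}
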